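\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\lb}{\langle\ell\rangle}
\newcommand{\bd}{\mathbf d}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sL}{\mathsf L}
\newcommand{\Srad}{\mathcal S_{\rm rad}}

\title{Nonuniqueness in inverse scattering with finitely many energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
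\maketitle

\begin{abstract}
We consider the recovery of a real Schwartz potential on $\R^n$, $n\ge2$, from its scattering matrices at finitely many positive energies. We prove that uniqueness fails for every choice of the energies. Any two smooth radial functions on a ball have radial Schwartz extensions with the same data, and the potentials that are not determined by the data are dense among the radial ones. We separate the energies by means of rapidly oscillating shells, and match the data by an iteration with a cubic error.
\end{abstract}

\section{Introduction}

In this paper, we ask whether a real Schwartz potential on $\R^n$, $n\ge2$, is determined by its full scattering matrices at finitely many positive energies. We show that it is not, however many energies are used and however they are chosen. The analysis concerns the radial Schr\"odinger equation, with all angular momenta and all the given energies treated simultaneously. It also applies to the Helmholtz equation with a variable refractive index.

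For $n\ge3$, one energy determines an exponentially decreasing potential. This is due to Novikov \cite{No}; see also \cite{ER,UV}. Potentials that are asymptotic sums of homogeneous terms are determined up to a Schwartz function \cite{JS,WY}. In the opposite direction, the work of Regge, Newton and Sabatier \cite{Re,Ne,Sa} gives radial potentials on $\R^3$ that decay like $|x|^{-3/2}$ and are transparent at one energy. The result closest to ours is that of Grinevich and Novikov \cite{GN}, who constructed radial Schwartz potentials on $\R^2$ that are transparent at one energy; see \cite{GN2} for a review. These constructions rest on an inverse scattering transform attached to a single energy, and give no control of the data at a second one.

Additional energies do impose further restrictions. No nonzero real Schwartz potential is transparent on an interval of energies \cite[Theorem 4]{GN}. Feldman, Salo and Uhlmann \cite[Question 1.4.7]{FSU} ask whether the data on an interval determine a Schwartz potential; see \cite{QXZ} for a partial answer. We settle the corresponding problem for finite sets of energies. We know of no earlier example, for any $n\ge2$, of distinct real Schwartz potentials with the same scattering matrices at two energies. The question for an interval is not resolved here, and we make no claim that our potentials are transparent.

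For arbitrary $n\ge2$ and energies $E_1,\dots,E_m>0$, our results are as follows.
\begin{itemize}
\item Any two real smooth radial functions on a closed ball extend to real radial Schwartz potentials whose scattering matrices agree at $E_1,\dots,E_m$ (Theorem~\ref{thm:cores}).
\item Every neighborhood of a real radial Schwartz potential contains two distinct such potentials whose scattering matrices agree at $E_1,\dots,E_m$ (Theorem~\ref{thm:dense}).
\item The second statement also holds for acoustic scattering at finitely many frequencies (Remark~\ref{rem:acoustic}).
\end{itemize}

\noindent
There are two difficulties. First, in the Born approximation all energies see the same Fourier transform, so that a mismatch cannot be corrected at each energy independently. We therefore add weak, rapidly oscillating shells to both potentials. In such a shell, a single perturbation acts as $m$ independently prescribed effective potentials, one for each energy. Second, correcting the angular momenta $\ell\le L$ requires an effective potential that extends to radius $L^2$, and this disturbs the angular momenta up to $L^2$. For a Newton scheme this is the critical loss identified by \L ojasiewicz and Zehnder \cite{LZ}. We add each correction to one potential and subtract it from the other. The new disturbance is then cubic, and the iteration converges in the Schwartz class.

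Several ingredients have antecedents. Effective potentials generated by fast oscillations are analyzed in \cite{DVW,Dr}, and the use of ever faster oscillations to remove an error goes back to Nash \cite{Na}. In Lemma~\ref{lem:separate} we solve an underdetermined linear equation by a differential operator, as in Gromov \cite[Section 2.3.8]{Gr}. In Lemma~\ref{lem:Born} we use a standard argument related to the uncertainty principle \cite{HJ}. Fixed point arguments were used to match finitely many scattering measurements in \cite{BCN}, and a sequence of Galerkin problems replaces Newton's method in \cite{ES}.

\section{Radial Schr\"odinger equation}

We let $\Srad$ be the space of real radial Schwartz functions on $\R^n$, which we also view as functions of $r=|x|$. For $V\in\Srad$, we consider
\begin{equation}\label{eq:PDE}
(-\Delta+\gamma_iV-E_i)\Psi=0,\qquad i=1,\dots,m .
\end{equation}

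\begin{assumption}
The dimension is $n\ge2$, the energies $E_i=k_i^2$, $k_i>0$, are distinct, and the coupling constants $\gamma_i$ are real and nonzero.
\end{assumption}

The Schr\"odinger equation has $\gamma_i=1$. A \emph{channel} is a pair $c=(\ell,i)$ with $\ell\in\{0,1,\dots\}$. In a given channel we write $k,E,\gamma$ for $k_i,E_i,\gamma_i$, and often omit the index $c$. Separation of variables leads to
\begin{equation}\label{eq:ODE}
u''=(z+\gamma V)u,\qquad z=\frac{\mu}{r^2}-E,\quad \mu=\nu^2-\frac14,\quad \nu=\ell+\frac{n-2}2 .
\end{equation}
For $V=0$ we have the solutions
\[
j(r)=\sqrt r\,J_\nu(kr),\qquad h(r)=\sqrt r\,H^{(1)}_\nu(kr),\qquad j=\operatorname{Re}h,\quad jh'-j'h=\frac{2\ii}{\pi}.
\]
The regular solution of \eqref{eq:ODE}, $u\sim r^{\nu+1/2}$ as $r\to0$, is asymptotic at infinity to a multiple of $\bar h+S_ch$. The scattering matrix of \eqref{eq:PDE} acts on spherical harmonics of degree $\ell$ as multiplication by $S_c$. We say that two potentials \emph{have the same data} if their numbers $S_c$ agree in all channels. This is equivalent to the equality of their $m$ scattering matrices.

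In Appendix~\ref{app} we show that, uniformly in the channel and for $1\le r\le\rho$,
\begin{equation}\label{eq:Bessel}
|h(\rho)|\le C|h(r)|,\qquad |j(r)h(r)|\le Cr,\qquad |h(r)|^{-1}\le Ce^{-\ell/(2r)} .
\end{equation}
For $\nu\ge1/2$ the first two bounds hold for all $0<r\le\rho$. We will also use the formally skew-adjoint operator
\begin{equation}\label{eq:cL}
\cL Q=Q'''-4zQ'-2z'Q=Q'''+4EQ'-4\mu\,r^{-1}(Q/r)',
\end{equation}
which annihilates products of solutions of $u''=zu$. We set $\lb=1+\ell$ and $s=n+10$.

\section{Scattering data}

\subsection{Exterior problem}

We fix $R_0\ge2$. A \emph{core} is a function $W\in\Srad$ supported in $r<R_0$. For $r\ge R_0$ its regular solution is a multiple of
\[
\varphi=j+T_ch,\qquad T_c=T_c(W)=\tfrac12(S_c-1).
\]
We treat $T=(T_c)$ as an independent variable. We let $\cT$ and $\cV$ be the Banach spaces of complex sequences, and of continuous complex functions on $[R_0,\infty)$, with the norms
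\[
\|T\|_\cT=\sup_c|T_c|\,|h_c(R_0)|^2,\qquad \|V\|_\cV=\sup_r r^{s+5}|V(r)| .
\]
We call $T\in\cT$ \emph{unitary} if $|1+2T_c|=1$ for all $c$. We define $\psi$ and $S=S_c(T,V)$ by
\begin{align}
\psi(r)&=\varphi(r)-\frac{\ii\pi\gamma}2\int_{R_0}^\infty\varphi(\min\{r,\rho\})\,h(\max\{r,\rho\})\,V(\rho)\psi(\rho)\dd\rho,\label{eq:LS}\\
S&=1+2T_c-\ii\pi\gamma\int_{R_0}^\infty\varphi V\psi\dd\rho .\nonumber
\end{align}
Then $\psi$ solves \eqref{eq:ODE} and is asymptotic to $(\bar h+Sh)/2$. At $R_0$ it has the Cauchy data of $\alpha\varphi$, where $\alpha=1-\frac{\ii\pi\gamma}2\int hV\psi$. Hence, for real $V$, the numbers $S_c(T(W),V)$ are the data of $W+V$. Given a unitary $T^0$, we write
\[
\sigma_c(T,V)=\frac{\ii}{\pi\gamma}\log\frac{S}{1+2T_c^0},\qquad y=y_c(T,V)=\frac{\psi^2}{S} .
\]

\begin{lemma}\label{lem:direct}
Let $T^0$ be unitary. There is $\varepsilon_0>0$ such that $\psi$, $\sigma$ and $y$ are analytic on the ball $\mathcal B=\{\|T-T^0\|_\cT+\|V\|_\cV<\varepsilon_0\}$. Uniformly on $\mathcal B$ and in the channel, we have $\frac12\le|S|\le2$, $|\sigma|\le C$, and
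\begin{gather}
|\psi|\le Cr/|h|,\qquad |y|\le Cr^2e^{-\ell/r},\qquad |y-j^2|\le Cr^2\lb^{-s-1},\label{eq:y}\\
\partial_V\sigma[b]=\int b\,y\dd r,\qquad |\sigma(T,V)-\sigma(\tilde T,V)|\le Ce^{-\ell/R_0}\|T-\tilde T\|_\cT .\label{eq:dsigma}
\end{gather}
If $T$ is unitary and $V$ is real, then $\sigma$ and $y$ are real.
\end{lemma}

\begin{proof}
By \eqref{eq:Bessel}, $|\varphi|\le Cr/|h|$, and the integral operator in \eqref{eq:LS} has norm at most $C\int\rho^2|V|$ with respect to $\sup|\psi h|/r$. The Neumann series gives the analyticity and the bound on $\psi$. It also gives $|\alpha|\le C$ and $|S-1-2T^0_c|\le C\varepsilon_0$. Furthermore,
\[
|\psi-j|+|S-1|\le \frac{C}{|h(R_0)|}+C\int_{R_0}^\infty\rho^2|V(\rho)|e^{-\ell/(2\rho)}\dd\rho\le C\lb^{-s-1},
\]
as $e^{-\ell/(2\rho)}\le C(\rho/\lb)^{s+1}$. This proves \eqref{eq:y}. Evaluating the Wronskian of two solutions at $R_0$ and at infinity, we get
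\[
\tilde S-S=2\alpha\tilde\alpha(\tilde T_c-T_c)-\ii\pi\gamma\int(\tilde V-V)\psi\tilde\psi\dd r,
\]
which implies \eqref{eq:dsigma}. For unitary $T$ and real $V$, both $\varphi$ and $\psi$ are constant multiples of real functions. The asymptotics of $\psi$ then shows that $|S|=1$ and that $\psi^2/S$ is real.
\end{proof}

\subsection{Born approximation}

We invert the Born approximation at each energy separately, using potentials that vanish on the core and near a given sequence of spheres.

\begin{lemma}\label{lem:Born}
There is $\delta\in(0,\frac14)$ with the following property. Let $R_1,R_2,\dots$ be a possibly empty sequence with $R_q\ge R_{q-1}+4$. Then there are real smooth functions $H_c$, vanishing for $r\le R_0+1$ and for $|r-R_q|\le\delta$, such that
\begin{equation}\label{eq:H}
\int H_{(\ell,i)}\,j_{(\ell',i)}^2\dd r=\delta_{\ell\ell'},\qquad
|H_c^{(\kappa)}(r)|\le C_{\kappa,p}\lb^{n-2}\bigl(1+r/\lb^2\bigr)^{-p}
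\end{equation}
for all $\kappa,p\ge0$. If $H^0_c$ corresponds to the empty sequence, then $r^4|H_c-H_c^0|\le CR_1^{-1/5}\lb^{n+8}$. The constants do not depend on the sequence.
\end{lemma}

\begin{proof}
Let $Z_\ell(\omega\cdot\omega')$ be the kernel of the projection onto spherical harmonics of degree $\ell$. For $U\in\Srad$, the expansion of a plane wave gives
\[
\widehat U(k(\omega-\omega'))=(2\pi)^nk^{2-n}\sum_\ell Z_\ell(\omega\cdot\omega')\int U j_{(\ell,i)}^2\dd r .
\]
We take a smooth $\chi$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$, and define $g\in\Srad$ by
\[
\widehat g(\xi)=(2\pi)^nk^{2-n}Z_\ell(\zeta)\,\chi\bigl(\lb^2(1+\zeta)\bigr),\qquad \zeta=1-\frac{|\xi|^2}{2k^2}.
\]
The polynomial $Z_\ell$ has degree $\ell$ and is $O(\lb^{n-2})$ on $[-1,1]$. By Markov's inequality and Taylor's formula, its $p$th derivative is $O(\lb^{n-2+2p})$ on $[-1-\lb^{-2},1]$. Hence $g$ satisfies \eqref{eq:H}. It remains to arrange the vanishing without changing $\widehat g$ on $|\xi|\le2k$.

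We fix $\eta\in\Srad$ such that $\widehat\eta$ has compact support, $0\le\widehat\eta\le1$, and $\widehat\eta=1$ for $|\xi|\le2\max k_i$. We let $0\le\theta_0\le1$ be a radial cutoff that equals $1$ for $r\le R_0+1$ and $0$ for $r\ge R_0+2$. We let $\theta_1$ be the sum over $q\ge1$ of translates of one cutoff, equal to $1$ for $|r-R_q|\le\delta$ and $0$ for $|r-R_q|\ge2\delta$. On $L^\infty(\R^n)$ we define $\mathsf A_af=\eta*(\theta_af)$, $a=0,1$.

The operator $\mathsf A_0$ is compact. If $f=\mathsf A_0f$, then $\|f\|_2\le\|\theta_0f\|_2<\infty$. Thus the real analytic function $f$ vanishes for large $r$, and $f=0$. Hence $I-\mathsf A_0$ is invertible. The support of $\theta_1$ meets each unit ball in a set of measure $O(\delta)$, so that
\[
\|\mathsf A_1\|=\sup_x\int|\eta(x-x')|\theta_1(x')\dd x'\le C\delta .
\]
We fix $\delta$ so that this is at most $\frac14$ and $(I-\mathsf A_0-\mathsf A_1)^{-1}$ is bounded independently of the sequence. We set
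\[
f=(I-\mathsf A_0-\mathsf A_1)^{-1}g,\qquad H_c=(1-\theta_0-\theta_1)f .
\]

With the weight $(1+r/a)^p$, the norm of $\mathsf A_1$ on $L^\infty$ is at most
\[
\tfrac14+\int|\eta(x)|\bigl((1+|x|/a)^p-1\bigr)\dd x\le\tfrac12\qquad\text{for } a\ge a_p\ge1 .
\]
We take $a=a_p\lb^2$ and write $f=(I-\mathsf A_1)^{-1}(g+\mathsf A_0f)$, where $\mathsf A_0f$ is a Schwartz function with seminorms $O(\|g\|_\infty)$. This gives the bound in \eqref{eq:H} for $f$. The bounds for its derivatives follow from $f=g+\eta*((\theta_0+\theta_1)f)$. The same identity shows that $\widehat H_c=\widehat g$ where $\widehat\eta=1$.

Finally, $f-f^0=(I-\mathsf A_0-\mathsf A_1)^{-1}\mathsf A_1f^0$, whence
\[
|H_c-H_c^0|\le C\|\theta_1f^0\|_\infty\le C\lb^nR_1^{-1}.
\]
We interpolate this with $r^5|H_c-H^0_c|\le C\lb^{n+8}$.
\end{proof}

We measure sequences $\bd=(d_c)$ in the norm $\|\bd\|=\sup_c\lb^s|d_c|$. We define the $m$-tuple of functions $\sH\bd$ by $(\sH\bd)_i=\sum_\ell d_{(\ell,i)}H_{(\ell,i)}$, and $\sH^0\bd$ likewise. Then
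\begin{equation}\label{eq:sH}
\begin{gathered}
\int(\sH\bd)_i\,j_c^2\dd r=d_c,\qquad \|\sH\bd\|_{C^\kappa}+\sup r^5|\sH\bd|\le C_\kappa\|\bd\|,\\
\sup r^4|\sH\bd-\sH^0\bd|\le CR_1^{-1/5}\|\bd\| .
\end{gathered}
\end{equation}
The effect of the core on this inversion is described by
\[
(K(T)\bd)_c=\int(\sH^0\bd)_i\,\bigl(y_c(T,0)-j_c^2\bigr)\dd r .
\]
By \eqref{eq:y}, $|(K(T)\bd)_c|\le C\lb^{-s-1}\|\bd\|$. Thus $K(T)$ is compact. It is analytic in $T$ near every unitary sequence, and $K(0)=0$.

\begin{definition}
A unitary $T\in\cT$ is regular if $I+K(T)$ is invertible.
\end{definition}

\subsection{Potentials with the same data}

The following proposition contains the main construction.

\begin{proposition}\label{prop:main}
Let $T^0$ be regular, and let $\mathcal U$ be a neighborhood of $0$ in $\Srad$. For all unitary $T^+,T^-$ sufficiently close to $T^0$ in $\cT$, there are $V^+,V^-\in\mathcal U$, supported in $r\ge R_0$, such that
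\[
S_c(T^+,V^+)=S_c(T^-,V^-)\qquad\text{for all }c .
\]
\end{proposition}

\noindent
We prove it in Section~\ref{sec:iteration}. Applying it to suitable cores, we obtain

\begin{theorem}\label{thm:cores}
Let all $\gamma_i$ be positive. Let $r_0>0$, and let $W^+,W^-$ be real smooth radial functions on $\R^n$. Then there are two potentials in $\Srad$, equal to $W^+$ and $W^-$, respectively, for $|x|\le r_0$, whose scattering matrices coincide at each of the energies $E_1,\dots,E_m$.
\end{theorem}

\begin{theorem}\label{thm:dense}
Every nonempty open subset of $\Srad$ contains two distinct potentials whose scattering matrices coincide at each of the energies $E_1,\dots,E_m$.
\end{theorem}

\noindent
Both theorems are proved in Section~\ref{sec:cores}.

\begin{remark}\label{rem:acoustic}
With $\gamma_i=-E_i$, equation \eqref{eq:PDE} becomes $\Delta\Psi+k_i^2(1+V)\Psi=0$. Thus, by Theorem~\ref{thm:dense}, the far field patterns at finitely many frequencies do not determine a positive refractive index $1+V$, even for arbitrarily small $V\in\Srad$.
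\end{remark}

\section{Asymptotic expansions in a shell}\label{sec:shell}

A shell is an interval $I=[R_-+\delta,R-\delta]$ with $R_0\le R_-\le R^{2/5}$, together with a large integer $N$. We set
\[
\Omega=R^N,\qquad t=\Omega^{-N},\qquad D=20N,\qquad M=2D,
\]
so that $\Omega^{-D}=t^{20}$. The potential in the shell will be close to $tP$, where
\[
P(r)=r^M\sum_{\lambda\in\Lambda}e^{\lambda r},\qquad \Lambda=\{\pm\ii\Omega,\pm2\ii\Omega,\dots,\pm\tfrac D2\ii\Omega\}.
\]

We write $X\lesssim Y$ if $X\le C(N)\Omega^CY$, where \emph{the exponent $C$ depends only on $n$ and $m$}. The constant $C(N)$ may depend on $N$ and on the fixed quantities $n,E_i,\gamma_i,R_0,\delta,T^0$, but not on $R$, $R_-$ or the channel. Only finitely many such inequalities occur in the paper. Since $t=\Omega^{-N}$, there are $N_*$ and a nondecreasing function $R_*(N)$ such that, in all of them,
\begin{equation}\label{eq:absorb}
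C(N)\Omega^C\le t^{-1/2}\qquad\text{for } N\ge N_*,\ R\ge R_*(N).
\end{equation}
We assume these lower bounds throughout. In this section, $O(\cdot)$ refers to $\lesssim$. We denote by $\|\cdot\|_*$ a $C^\kappa$ norm whose order depends only on $N$ and may change from line to line. For any fixed $a$, we have
\begin{equation}\label{eq:exp}
\lb^se^{-\ell/(2R_-+4)}\lesssim t^a\quad(\ell>R^{9/20}),\qquad \lb^se^{-\ell/R}\lesssim t^a\quad(\ell>R^2).
\end{equation}

\subsection{Formal solutions}

We let $u,v$ be symbols for a free solution and its derivative. Thus we extend $\partial=\mathrm d/\mathrm dr$ by $\partial u=v$ and $\partial v=zu$, and we put $\sL=\partial^2-z$. We treat $\mu$ as an indeterminate.

A linear or quadratic form in $u,v$ is \emph{moderate} if it is a sum of at most $C(N)$ monomials, each with a coefficient
\[
\beta\,e^{\lambda r}r^a\mu^b,\qquad |\beta|\lesssim1,\quad\lambda\in\ii\Omega\mathbb Z,\quad |\lambda|/\Omega,\ |a|,\ b\le CN .
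\]
Here $a$ and $b\ge0$ are integers, $C$ depends only on $m$, and $\beta$ may depend on $i$ but not on $\ell$. For $r\in I$ and $\ell\le R^2$ these coefficients are $O(1)$, because $R^{CN}=\Omega^C$. The \emph{mean} of a form is the sum of its terms with $\lambda=0$.

For a linear form $w$ without exponentials, we define
\begin{equation}\label{eq:w}
w_{-1}=0,\qquad w_0=w,\qquad w_p=-2\partial w_{p-1}-\sL w_{p-2}.
\end{equation}

\begin{lemma}\label{lem:formal}
There are real moderate linear forms $u_0=u,u_1,\dots,u_{20}$ such that
\[
\tilde u=\sum_{p=0}^{20}(\gamma t)^pu_p\qquad\text{satisfies}\qquad \sL\tilde u-\gamma tP\tilde u=t^{20}\cdot(\text{a moderate form}).
\]
Moreover, $u_1=\sum_{\lambda\in\Lambda}e^{\lambda r}\sum_{p<D}\lambda^{-p-2}w_p$ with $w=r^Mu$.
\end{lemma}

\begin{proof}
We solve $\sL u_p=Pu_{p-1}$ successively, up to $t^{20}$ times a moderate form. We use the linear involution $\iota$ given by $r\mapsto-r$, $e^{\lambda r}\mapsto e^{-\lambda r}$, $u\mapsto u$, $v\mapsto-v$, which anticommutes with $\partial$. We show by induction that $u_p$ can be taken $\iota$-invariant and free of negative powers of $r$. If this holds for $u_{p-1}$, then $Pu_{p-1}$ is $\iota$-invariant and divisible by $r^M$.

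To each term $e^{\lambda r}w$ of $Pu_{p-1}$ with $\lambda\ne0$, we assign $e^{\lambda r}\sum_{a<D}\lambda^{-a-2}w_a$. By \eqref{eq:w}, the operator $\sL$ maps this to
\[
e^{\lambda r}\bigl(w-\lambda^{-D}w_D+\lambda^{-D-1}\sL w_{D-1}\bigr),
\]
where $|\lambda|^{-D}\le t^{20}$. The form $w_a$ is divisible by $r^{M-2a}$, so no negative powers occur. The assignment commutes with $\iota$, because $(\iota w)_a=(-1)^a\iota(w_a)$.

The mean of $Pu_{p-1}$ is $Fu+Gv$, where $F$ is an even and $G$ an odd polynomial in $r$. With $X=\frac12(\int_0^rG-Q')$, the equation $\sL(Xu+Qv)=Fu+Gv$ is equivalent to $\cL Q=G'-2F$. Now
\[
\cL r^a=4Ea\,r^{a-1}+(a-1)\bigl(a(a-2)-4\mu\bigr)r^{a-3},
\]
and the second term vanishes for $a=1$. Descending from the highest power, we find an odd polynomial $Q$ that solves the equation. Its coefficients are polynomials in $\mu$ of degree at most $CN$, and $X$ is even.

We let $u_p$ be the sum of these contributions. All the operations commute with complex conjugation and preserve moderate forms.
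\end{proof}

\subsection{Separation of the energies}

From now on, $w_p$ is defined with $w=r^Mu$, and $Y_p=uw_p$. For quadratic forms with compactly supported coefficients, $X\equiv X'$ means that $X-X'=\partial\Phi$ for another such form $\Phi$. For test functions $g,Q$, integration by parts gives
\begin{equation}\label{eq:reduce}
g\,uv\equiv-\tfrac12g'u^2,\qquad g\,v^2\equiv(\tfrac12g''-zg)u^2,\qquad(\cL Q)u^2\equiv0 .
\end{equation}
In the next lemma, $E$ is also an indeterminate.

\begin{lemma}\label{lem:separate}
Let $\pi(\mu,E)$ be a polynomial of degree at most $p$ with coefficients in $\R[M,r,r^{-1}]$. There are differential operators $\mathcal D_0,\dots,\mathcal D_p$, with coefficients in $\R[M,r,r^{-1}]$, such that, for every test function $g$,
\[
g\,\pi\,u^2\equiv\sum_{a=0}^pr^{-M}(\mathcal D_ag)\,Y_{2a}.
\]
\end{lemma}

\begin{proof}
We use induction on $p$, starting from $Y_0=r^Mu^2$. By \emph{lower terms} we mean sums of expressions $g^{(\kappa)}\pi_1u^2$ with $\deg\pi_1\le p-1$. The induction hypothesis applies to them.

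We give weight $0$ to $u$, weight $1$ to $v$, and weight $2$ to $\mu$ and $E$. By \eqref{eq:reduce}, $g$ times a quadratic form of weight at most $2p-1$ is equivalent to lower terms. We write $\partial=\partial_0+\partial_1$, where $\partial_1$ differentiates the coefficients and $\partial_0$ acts on $u,v$. Then $\partial_1$ does not raise the weight, and $\partial_0^2=z$ on linear forms. Hence $\sL$ raises the weight by at most one. By \eqref{eq:w}, $w_a-(-2\partial_0)^aw$ has weight at most $a-1$. Therefore
\begin{equation}\label{eq:top}
g\,z^pu^2\equiv4^{-p}r^{-M}g\,Y_{2p}+\text{lower terms}.
\end{equation}

As $rz'=-2(z+E)$, we have $\cL(rG)=(rG)'''-4zrG'+4EG$. We take $G=E^{a-1}z^bg$, with $a+b=p$ and $a\ge1$, in the last relation of \eqref{eq:reduce}. This yields
\[
(2b+1)\,g\,E^az^bu^2\equiv(rg'-2bg)\,E^{a-1}z^{b+1}u^2+\text{lower terms}.
\]
Repeating this step, we reduce every monomial $E^az^b$ of degree $p$ to \eqref{eq:top}. Since $\mu=r^2(z+E)$, the lemma follows.
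\end{proof}

Let $U=(U_1,\dots,U_m)$ be real smooth functions supported in $I$. As the energies are distinct, there are fixed linear combinations $g_0,\dots,g_{m-1}$ of the $U_i$ with $\gamma_i\sum_pg_pE_i^p=U_i$. Lemma~\ref{lem:separate} gives real functions $f_0,\dots,f_{m-1}$, \emph{the same for all channels}, such that
\[
\gamma_i\sum_{p<m}f_pY_{2p}\equiv U_iu^2\qquad\text{at }E=E_i .
\]
The set $\Lambda$ has $D$ elements. By solving a Vandermonde system, we find numbers $\beta_{p\lambda}$ with
\[
\sum_{\lambda\in\Lambda}\beta_{p\lambda}\lambda^{-a-2}=\delta_{a,2p}\quad(0\le a<D),\qquad|\beta_{p\lambda}|\le C(N)\Omega^{2p+2}.
\]
By uniqueness, $\beta_{p,-\lambda}=\overline{\beta_{p\lambda}}$. We define the real function
\[
\sE U=\frac1{2t}\sum_{p<m}f_p\sum_{\lambda\in\Lambda}\beta_{p\lambda}e^{-\lambda r}.
\]
It is supported in $I$, is linear in $U$, and satisfies
\begin{equation}\label{eq:Ebound}
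\|\sE U\|_{C^\kappa}\le C(N,\kappa)\,\Omega^{C+\kappa}t^{-1}\|U\|_{C^{\kappa+C}} .
\end{equation}

By a \emph{$U$-form} we mean a sum of the derivatives of $U_1,\dots,U_m$ of order at most $C(N)$, each multiplied by a moderate quadratic form that does not depend on $U$.

\begin{lemma}\label{lem:identity}
For each $i$ there are real $U$-forms $\Theta,\Phi,\Xi$, with $\Theta$ free of exponentials, such that
\begin{equation}\label{eq:identity}
(\sE U)\,\tilde u^2=U_iu^2+t\,\Theta+t^{-1}\partial\Phi+t^{19}\,\Xi .
\end{equation}
\end{lemma}

\begin{proof}
We have $\tilde u^2=u^2+2\gamma t\,uu_1+t^2X$ with $X$ moderate. After multiplication by $\sE U$, the three terms have the means $0$, $\gamma\sum_pf_pY_{2p}$ and $t\Theta$, respectively. The second mean differs from $U_iu^2$ by $\partial$ of a $U$-form, which is supplied by the proof of Lemma~\ref{lem:separate}. The remaining terms are $t^{-1}e^{\lambda r}X_\lambda$, where $\lambda\ne0$ and $X_\lambda$ is a $U$-form without exponentials. For these we use
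\[
e^{\lambda r}X_\lambda=\partial\Bigl(e^{\lambda r}\sum_{a<D}(-1)^a\lambda^{-a-1}\partial^aX_\lambda\Bigr)+\lambda^{-D}e^{\lambda r}\partial^DX_\lambda .\qedhere
\]
\end{proof}

\subsection{Effective potentials}

We now show that $\sE U$ acts at the energy $E_i$ as the potential $U_i$. In the channels that do not penetrate to $R_-$, a small modification of $U$ gives much higher accuracy.

\begin{proposition}\label{prop:shell}
There is a linear map $U\mapsto U^\sharp$ on real smooth $m$-tuples supported in $I$, with
\begin{equation}\label{eq:sharp}
\|U^\sharp-U\|_{C^\kappa}\le C(N,\kappa)\,\Omega^Ct\,\|U\|_{C^{\kappa+C(N)}},
\end{equation}
such that the following holds for $(T,V)\in\mathcal B$ and $y=y_c(T,V)$.
\begin{enumerate}
\item[(a)] If $|V-tP|\le t^2$ on $I$, then in all channels
\[
\lb^s\Bigl|\int(\sE U-U_i)\,y\dd r\Bigr|\lesssim t\|U\|_* .
\]
\item[(b)] If $V=tP$ on $I$, then for $R^{9/20}<\ell\le R^2$
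\[
\Bigl|\int(\sE U^\sharp)\,y\dd r\Bigr|\lesssim\Bigl|\int U_i\,j^2\dd r\Bigr|+t^{19}\|U\|_* .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Part I: proof of (a).} For $\ell>R^2$ the statement follows from \eqref{eq:y}, \eqref{eq:exp} and \eqref{eq:Ebound}. We let $\ell\le R^2$, so that $\lb^s\lesssim1$.

We define the matrix $\mathcal G(r)$ by $(\tilde u,\partial\tilde u)^{\rm T}=\mathcal G\,(u,v)^{\rm T}$. By Lemma~\ref{lem:formal}, on $I$,
\[
\mathcal G=I_2+O(t),\qquad \mathcal G'+\mathcal GZ=\begin{pmatrix}0&1\\z+\gamma tP&0\end{pmatrix}\mathcal G+O(t^{20}),\qquad Z=\begin{pmatrix}0&1\\z&0\end{pmatrix},
\]
where $I_2$ is the unit matrix. We put $\mathbf v=\mathcal G^{-1}(\psi,\psi')^{\rm T}$, $\mathbf j=(j,j')^{\rm T}$ and $\mathbf h=(h,h')^{\rm T}$.

On an interval of length $\delta$, the derivative of a solution of \eqref{eq:ODE} is at most $C\lb^2$ times the supremum of the solution. We use this on $[r-\delta,r]$ for $\psi$ and $j$, and on $[r,r+\delta]$ for $h$. With \eqref{eq:Bessel} and \eqref{eq:y}, we get on $I$
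\begin{equation}\label{eq:v}
|\mathbf v|+|\mathbf j|\lesssim\frac1{|h|}\lesssim1,\qquad|\mathbf h|\lesssim|h|,\qquad|\mathbf v'-Z\mathbf v|\lesssim\frac{t^{20}+|V-tP|}{|h|}.
\end{equation}

We substitute $\mathbf v(r)$ for $(u,v)^{\rm T}$ in \eqref{eq:identity}. Then $\tilde u$ becomes $\psi$, and $u$ becomes $\psi+O(t)$. By \eqref{eq:v}, $\partial\Phi$ differs from the derivative of $\Phi(r,\mathbf v(r))$ by $O(t^2\|U\|_*)$, and this derivative has integral zero. Integrating and dividing by $S$, we obtain (a).

\textbf{Part II: comparison with the free solution.} We now let $V=tP$ on $I$ and $R^{9/20}<\ell\le R^2$. We write $\mathbf v=a_1(r)\mathbf j+a_2(r)\mathbf h$. As $\det(\mathbf j,\mathbf h)=2\ii/\pi$, Cramer's rule and \eqref{eq:v} give
\[
|a_1|\lesssim1,\qquad|a_1'|\lesssim t^{20},\qquad|a_2|\lesssim|h|^{-2},\qquad|a_2'|\lesssim t^{20}|h|^{-2}.
\]
We integrate from $r_-=R_-+\delta$. By \eqref{eq:Bessel} and \eqref{eq:exp},
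\[
|a_2(r)\mathbf h(r)|\lesssim\frac{|h(r)|}{|h(r_-)|^2}+\frac{t^{20}}{|h(r)|}\lesssim\frac1{|h(r_-)|}+t^{20}\lesssim t^{20}.
\]
Let $\tilde\jmath$ be the value of $\tilde u$ at $(u,v)=(j,j')$. We have shown that
\begin{equation}\label{eq:compare}
\psi=a_1(r_-)\,\tilde\jmath+O(t^{20})\quad\text{on }I,\qquad|a_1(r_-)|\lesssim1 .
\end{equation}

\textbf{Part III: construction of $U^\sharp$.} We substitute $(j,j')$ in \eqref{eq:identity}. The integral of $\partial\Phi$ now vanishes. Applying \eqref{eq:reduce} to $\Theta$, we find
\[
\int(\sE U)\,\tilde\jmath^{\,2}=\int U_i\,j^2+t\sum_{b\le CN}\mu^b\int F_b\,j^2+O(t^{19}\|U\|_*).
\]
The real functions $F_b$ are supported in $I$, are linear in $U$, and depend on $i$ but not on $\ell$. They satisfy $\|F_b\|_{C^\kappa}\le C(N,\kappa)\Omega^C\|U\|_{C^{\kappa+C(N)}}$.

We remove the powers of $\mu$ as follows. For $F$ smooth on $[0,\infty)$ and zero for $r\ge R-\delta$, we set
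\[
Q=-r\int_r^\infty\rho F(\rho)\dd\rho,\qquad \mathsf JF=\tfrac14Q'''+EQ' .
\]
Then $\mathsf JF$ is a function of the same kind, and $\|\mathsf JF\|_{C^\kappa}\le C_\kappa R^2\|F\|_{C^{\kappa+2}}$. By \eqref{eq:cL}, $\cL Q=4(\mathsf JF-\mu F)$. As $\cL j^2=0$, and as there are no boundary terms at $r=0$ for $\nu\ge1$, we get
\[
\mu\int_0^\infty Fj^2=\int_0^\infty(\mathsf JF)j^2 .
\]
We let $\zeta(r)$ be a translate of a fixed cutoff, equal to $0$ for $r\le R_-+1$ and $1$ for $r\ge R_-+2$, and define
\[
(\mathsf RU)_i=-t\,\zeta\sum_b\mathsf J^bF_b .
\]
These functions are supported in $I$. Since $R^{2b}\le\Omega^C$, the $C^\kappa$ norm of $\mathsf RU$ is bounded by the right-hand side of \eqref{eq:sharp}. By \eqref{eq:Bessel} and \eqref{eq:exp}, inserting $\zeta$ changes the integrals by $O(t^{19}\|U\|_*)$. Thus
\[
\int(\sE U)\,\tilde\jmath^{\,2}=\int(U-\mathsf RU)_i\,j^2+O(t^{19}\|U\|_*).
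\]
We apply this to $U^\sharp=\sum_{p=0}^{19}\mathsf R^pU$, which satisfies \eqref{eq:sharp} and $U^\sharp-\mathsf RU^\sharp=U-\mathsf R^{20}U$. Together with \eqref{eq:compare} and \eqref{eq:Ebound}, this proves (b).
\end{proof}

\section{Iteration and proof of Proposition~\ref{prop:main}}\label{sec:iteration}

\subsection{Choice of the shells}

We put $K=K(T^0)$ and $C_0=\|(I+K)^{-1}\|$. We choose, in this order, a small $\varepsilon_1\le\varepsilon_0/4$, a large $N_1\ge\max\{N_*,51\}$, and a large $R_1\ge R_*(N_1)$ with $R_1^{2/5}\ge R_0$. For $q\ge1$ we set
\[
R_{q+1}=R_q^{5/2},\qquad N_{q+1}=\begin{cases}N_q+1,&R_{q+1}\ge R_*(N_q+1),\\N_q,&\text{otherwise.}\end{cases}
\]
Then $N_q\to\infty$ and $R_q\ge R_*(N_q)$. The objects of Section~\ref{sec:shell} for $(R_-,R,N)=(R_{q-1},R_q,N_q)$ carry the index $q$. As $\frac52(\frac{52}{51})^2<2.6$, we have
\begin{equation}\label{eq:scales}
t_q^{2.6}\le t_{q+1}\le t_q^{2.5}.
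\end{equation}
We take $\chi_q\in C_c^\infty((R_{q-1},R_q))$, equal to $1$ on the $q$th shell $I_q$, with derivatives bounded uniformly in $q$. We define
\[
A=\sum_{q\ge1}t_q\chi_qP_q,\qquad \mathbf F(B)=\bigl(\sigma_c(T^+,A+B)-\sigma_c(T^-,A-B)\bigr)_c .
\]
Our aim is to solve $\mathbf F(B)=0$ and to take $V^\pm=A\pm B$.

We let $\sH$ correspond to the sequence $(R_q)$. Since $\sH\bd$ vanishes between the shells, its restriction $U^q$ to $I_q$, extended by zero, is smooth. At step $q$ we use the corrections
\[
b_q(\bd)=\sum_{p<q}\sE_pU^p+\sE_q(U^q)^\sharp .
\]
The terms have disjoint supports. By \eqref{eq:sH}, \eqref{eq:Ebound} and \eqref{eq:sharp},
\begin{equation}\label{eq:b}
\|b_q(\bd)\|_{C^\kappa}\le C(N_q,\kappa)\,\Omega_q^{C+\kappa}t_q^{-1}\|\bd\|,\qquad\|\chi_qP_q\|_{C^\kappa}\le C(N_q,\kappa)\,\Omega_q^{C+\kappa},
\end{equation}
where we may take $C(N,\kappa)$ nondecreasing in both arguments. These constants do not depend on the radii, so we may assume from the outset that $R_*(N)\ge C(N,N)$.

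We will have $\|\bd\|\le2C_0t_q^{10}$ at step $q$. Then $\|b_q(\bd)\|_\cV\lesssim t_q^9$, and hence $\|b_q(\bd)\|_\cV\le t_q^8$. Moreover, for $\kappa\le N_q$,
\begin{equation}\label{eq:Schwartz}
R_q^\kappa\bigl(\|t_q\chi_qP_q\|_{C^\kappa}+\|b_q(\bd)\|_{C^\kappa}\bigr)\le(1+2C_0)\,\Omega_q^{C+2\kappa+1-N_q}.
\end{equation}
As $N_q\to\infty$, both $A$ and any sum of such corrections, one for each $q$, converge in $\Srad$. For $N_1$ and $R_1$ large, all the resulting potentials $A\pm B$ lie in $\mathcal U$ and have $\cV$ norm at most $\varepsilon_1/2$.

Finally, we take $T^\pm$ so close to $T^0$ that $\|T^\pm-T^0\|_\cT\le\varepsilon_1/2$ and, by \eqref{eq:dsigma}, $\|\mathbf F(0)\|\le t_1^{10}$.

\subsection{Induction step}

\begin{lemma}\label{lem:step}
Let $q\ge1$ and $B=\sum_{p<q}b_p(\bd_p)$, with real $\bd_p$ satisfying $\|\bd_p\|\le2C_0t_p^{10}$. If $\|\mathbf F(B)\|\le t_q^{10}$, then there is a real $\bd_q$ such that
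\[
\|\bd_q\|\le2C_0t_q^{10},\qquad\|\mathbf F(B+b_q(\bd_q))\|\le t_{q+1}^{10}.
\]
\end{lemma}

\begin{proof}
We write $t=t_q$, $R=R_q$, $L=R^{9/20}$ and $b=b_q(\bd)$, and let $\lesssim$ refer to the $q$th shell. We let $\Pi$ be the projection onto the channels with $\ell\le L$. We consider real $\bd=\Pi\bd$ with $\|\bd\|\le2C_0t^{10}$.

For $r\ge R$ and $\ell\le L$ we have $r/\lb^2\ge r^{1/10}/4$. Thus \eqref{eq:H}, with $p$ depending on $N_q$, gives
\begin{equation}\label{eq:tail}
\int_R^\infty r^2|\sH\bd|\dd r\lesssim t^{19}\|\bd\| .
\end{equation}

\textbf{Part I: the channels $\ell\le L$.} We put $y^\pm=y(T^\pm,A\pm B)$. By \eqref{eq:dsigma} and Cauchy's estimates,
\begin{equation}\label{eq:Taylor}
\lb^s\Bigl|F_c(B+b)-F_c(B)-\int b\,(y^++y^-)\dd r\Bigr|\le CL^s\|b\|_\cV^2\lesssim t^8\|\bd\| .
\end{equation}
On $I_p$ only the corrections with index $p'\ge p$ contribute to $B$, so that $|B|\le\sum_{p'\ge p}t_{p'}^8\le t_p^2$ there. Hence Proposition~\ref{prop:shell}(a) applies in every shell $p\le q$. Together with \eqref{eq:sharp}, \eqref{eq:tail} and \eqref{eq:absorb}, it gives
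\[
\lb^s\Bigl|\int\bigl(b-(\sH\bd)_i\bigr)y^\pm\dd r\Bigr|\le C\sum_{p\le q}t_p^{1/2}\|\bd\|\le Ct_1^{1/2}\|\bd\| .
\]
Cauchy's estimates, applied to the last bound in \eqref{eq:y}, show that $|y^\pm-y(T^0,0)|\le C\varepsilon_1r^2\lb^{-s-1}$. Thus, by \eqref{eq:sH},
\[
\lb^s\Bigl|\int(\sH\bd)_i\,y^\pm\dd r-d_c-(K\bd)_c\Bigr|\le C(\varepsilon_1+R_1^{-1/5})\|\bd\| .
\]
The constants in the last two displays do not depend on $q$, $\varepsilon_1$, $N_1$ or $R_1$. For $\varepsilon_1$ small and $R_1$ large, we combine them with \eqref{eq:Taylor} and conclude that
\[
\Pi\mathbf F(B+b)=\Pi\mathbf F(B)+2(I+\Pi K)\bd+\mathbf e(\bd),\qquad\|\mathbf e(\bd)\|\le\frac{\|\bd\|}{2C_0},
\]
where $\mathbf e$ is continuous and real.

As $\|K-\Pi K\|\le C/L$, for large $R_1$ the operator $I+\Pi K$ has an inverse of norm at most $2C_0$. This inverse preserves the range of $\Pi$. Therefore
\[
\bd\mapsto-\tfrac12(I+\Pi K)^{-1}\bigl(\Pi\mathbf F(B)+\mathbf e(\bd)\bigr)
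\]
maps our finite-dimensional ball into itself. By Brouwer's theorem it has a fixed point $\bd=\bd_q$, for which $\Pi\mathbf F(B+b)=0$.

\textbf{Part II: the channels $\ell>L$.} The function $B+b$ is supported in $r\le R$. For $\ell>R^2$, \eqref{eq:y}, \eqref{eq:dsigma} and \eqref{eq:exp} give
\[
\lb^s|F_c(B+b)|\le C\lb^se^{-\ell/R}\lesssim t^{27}.
\]

We now let $L<\ell\le R^2$. As $B$ is supported in $r\le R_{q-1}$, deleting $B$ and replacing $T^-$ by $T^+$ changes $F_c(B+b)$ by at most $Ce^{-\ell/R_{q-1}}\lesssim t^{27}$. What remains is odd in $b$. With $y=y(T^+,A)$, Cauchy's estimates give
\[
\Bigl|\sigma(T^+,A+b)-\sigma(T^+,A-b)-2\int b\,y\dd r\Bigr|\le C\|b\|_\cV^3\lesssim t^{27}.
\]
The shells $p<q$ contribute at most $Ce^{-\ell/R_{q-1}}$ to $\int b\,y$. In the $q$th shell we use Proposition~\ref{prop:shell}(b). Since $\int(\sH\bd)_ij^2=d_c=0$, we have
\[
\Bigl|\int U^q_i\,j^2\Bigr|\le\int_0^{R_{q-1}}|\sH\bd|\,j^2+\int_R^\infty|\sH\bd|\,j^2\lesssim t^{19}\|\bd\|
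\]
by \eqref{eq:Bessel}, \eqref{eq:exp} and \eqref{eq:tail}. Hence $|\int b\,y|\lesssim t^{27}$.

As $\lb^s\lesssim1$ in this range, we have shown that $\|\mathbf F(B+b)\|\lesssim t^{27}$. By \eqref{eq:absorb} and \eqref{eq:scales}, $\|\mathbf F(B+b)\|\le t^{26}\le t_{q+1}^{10}$.
\end{proof}

We apply the lemma for $q=1,2,\dots$. By \eqref{eq:Schwartz}, the series $B=\sum_qb_q(\bd_q)$ converges in $\Srad$. By the continuity of each $\sigma_c$, we have $\mathbf F(B)=0$. Thus $V^\pm=A\pm B$ have the properties stated in Proposition~\ref{prop:main}. \qed

\section{Cores and proofs of Theorems~\ref{thm:cores} and \ref{thm:dense}}\label{sec:cores}

If a core $W$ vanishes for $r\ge\rho$ and has the regular solution $u$, then
\begin{equation}\label{eq:T}
T_c(W)=-\frac{uj'-u'j}{uh'-u'h}\bigg|_{r=\rho}.
\end{equation}
The denominator is nonzero for real $W$. As $\nu\to\infty$, locally uniformly in $\operatorname{Re}\rho>0$, the series for the Bessel functions give
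\[
j\sim\frac{\sqrt\rho}{\Gamma(\nu+1)}\Bigl(\frac{k\rho}2\Bigr)^\nu,\qquad h\sim\frac{\sqrt\rho\,\Gamma(\nu)}{\ii\pi}\Bigl(\frac2{k\rho}\Bigr)^\nu,\qquad\frac{\rho j'}{j}\sim\nu,\qquad\frac{\rho h'}{h}\sim-\nu .
\]
Consequently, for large $\ell$,
\begin{equation}\label{eq:Tbound}
|T_c|\,|h(R_0)|^2\le C(|\rho|/R_0)^{2\nu}\qquad\text{if } u(\rho)=0\ \text{ or }\ \operatorname{Re}\frac{\rho u'(\rho)}{u(\rho)}\ge0 .
\end{equation}
We will use that a locally bounded map into $\cT$ with analytic components is analytic. We will also use the analytic Fredholm theorem: if $K(\tau)$ is an analytic family of compact operators on a connected open subset of $\mathbb C$, and $I+K(\tau)$ is invertible at one point, then it is invertible outside a discrete set.

\subsection{Prescribed cores}

Here we prove Theorem~\ref{thm:cores}. We cut off $W^\pm$ so that they vanish for $r\ge r_1=r_0+1$, and take $R_0=2(r_0+2)$. For $0<\rho<R_0/2$, the ball of radius $\rho$ with the Dirichlet condition has the unitary sequence
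\[
T^\rho_c=-j(\rho)/h(\rho).
\]
By \eqref{eq:Tbound}, $\rho\mapsto T^\rho\in\cT$ is analytic near the interval $(0,R_0/2)$. For $\nu\ge1/2$, \eqref{eq:Bessel} gives $|T_c^\rho||h(R_0)|^2\le C\rho$, while for $\nu=0$ we have $T^\rho_c\to0$ as $\rho\to0$. Thus $T^\rho\to0$ in $\cT$, and $T^\rho$ is regular for small $\rho$. By the analytic Fredholm theorem, we can fix $\rho\in(r_1,R_0/2)$ for which $T^0=T^\rho$ is regular.

We take a smooth function $\beta$ that is positive on $(r_1,\rho)$ and zero elsewhere. We claim that
\begin{equation}\label{eq:barrier}
T(W^\pm+\tau\beta)\to T^\rho\quad\text{in }\cT\qquad\text{as }\tau\to+\infty .
\end{equation}
We write $Q_\tau=z+\gamma(W^\pm+\tau\beta)$. For large $\ell$, independently of $\tau\ge0$, we have $Q_\tau>0$ on $(0,\rho]$, and hence $u,u'>0$ there. Thus \eqref{eq:Tbound} holds uniformly in $\tau$. By \eqref{eq:T}, it then suffices to show that $u(\rho)/u'(\rho)\to0$ in each fixed channel.

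The Cauchy data of $u$ at $r_1$ do not depend on $\tau$. We fix a small $\varepsilon>0$. By Sturm comparison with $\tau=0$, the solution $u$ has no zero in $(r_1,r_1+\varepsilon]$, and $f=u'/u$ is bounded below at $r_1+\varepsilon$, uniformly in $\tau$. We have $f'=Q_\tau-f^2$, and $Q_\tau\to+\infty$ uniformly on $[r_1+\varepsilon,\rho-\varepsilon]$. Comparison with the constant coefficient equation gives $f(\rho-\varepsilon)\to+\infty$. On $[\rho-\varepsilon,\rho]$, the function $g=u/u'$ satisfies $g'=1-Q_\tau g^2\le1+Cg^2$. Hence $0<g(\rho)\le2\varepsilon$ for large $\tau$. This proves \eqref{eq:barrier}.

For large $\tau$, Proposition~\ref{prop:main} applies to $T^\pm=T(W^\pm+\tau\beta)$. The potentials $W^\pm+\tau\beta+V^\pm$ belong to $\Srad$, have the same data, and equal $W^\pm$ for $r\le r_0$. \qed

\subsection{Density}

Here we prove Theorem~\ref{thm:dense}. The given open set $\mathcal O$ contains a compactly supported $W\ne0$. We take $\rho\ge1$ such that $W$ vanishes for $r\ge\rho$, and set $R_0=2\rho$. For $\tau\in\mathbb C$, the regular solution for $\tau W$ is entire in $\tau$ and satisfies
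\[
u(r)=r^{\nu+1/2}+\frac1{2\nu}\int_0^r\sqrt{rr'}\,\Bigl(\frac{r^\nu}{r'^{\,\nu}}-\frac{r'^{\,\nu}}{r^\nu}\Bigr)\bigl(\gamma\tau W(r')-E\bigr)u(r')\dd r',\qquad\nu>0 .
\]
Iteration shows that $\rho u'(\rho)/(\nu u(\rho))\to1$ as $\nu\to\infty$, locally uniformly in $\tau$. By \eqref{eq:T} and \eqref{eq:Tbound}, $\tau\mapsto T(\tau W)\in\cT$ is analytic near the real axis, and it vanishes at $\tau=0$. Hence $T(\tau W)$ is regular for all real $\tau$ outside a discrete set.

We choose such a $\tau$ with $\tau W\in\mathcal O$, and a neighborhood $\mathcal U$ of $0$ with $\tau W+\mathcal U+\mathcal U\subset\mathcal O$. For real $\tau'\ne\tau$ close to $\tau$, we apply Proposition~\ref{prop:main} with $T^0=T^-=T(\tau W)$ and $T^+=T(\tau'W)$. The potentials $\tau'W+V^+$ and $\tau W+V^-$ lie in $\mathcal O$, have the same data, and differ in $r<R_0$. \qed

\appendix

\section{Bessel functions}\label{app}

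In this appendix we prove \eqref{eq:Bessel}. We use Nicholson's formula,
\[
|H^{(1)}_\nu(x)|^2=\frac8{\pi^2}\int_0^\infty K_0(2x\sinh\tau)\cosh(2\nu\tau)\dd\tau,\qquad x>0,
\]
where $K_0$ is the Macdonald function, and its consequence that $x|H^{(1)}_\nu(x)|^2$ is nonincreasing for $\nu\ge1/2$ \cite[Sections 13.73 and 13.74]{Wa}.

For $\nu\ge1/2$, the first bound in \eqref{eq:Bessel} is this monotonicity. We write $h=-\ii|h|e^{\ii\vartheta}$ with $\vartheta(0^+)=0$. The Wronskian gives $\vartheta'=\frac2\pi|h|^{-2}$, so that $0\le\vartheta(r)\le\frac2\pi r|h(r)|^{-2}$. Therefore
\[
|jh|=|h|^2|\sin\vartheta|\le\frac2\pi r\qquad\text{for all }r>0 .
\]
The only other case is $\nu=0$, in which $|h|$ is bounded above and below on $[1,\infty)$.

For the third bound, we restrict Nicholson's integral to $1/(2r)\le\tau\le1/r$. For $r\ge1$ we have $2kr\sinh\tau\le2k\sinh1$ on this interval. As $K_0$ is positive and decreasing,
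\[
|h(r)|^2\ge\frac4{\pi^2}K_0(2k\sinh1)\cosh(\nu/r),
\]
which implies the bound, since $\nu\ge\ell$.

\end{document}
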